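\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\bv}{\mathbf v}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\fS}{\mathfrak S}

\begin{document}

\title{Rigid bodies in a Boltzmann gas in a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finitely many rigid bodies of arbitrary $C^2$ shape which translate and rotate in a three-dimensional vessel filled with a hard-sphere Boltzmann gas. All surfaces reflect diffusely, and the bodies are driven by the stress of the gas. For free bodies and data near equilibrium, we construct global solutions and show that the bodies come to rest exponentially fast. For data of bounded variation, the solution is unique and the final configuration depends on the data in a Lipschitz way. For elastically suspended bodies and slightly non-isothermal walls, we construct a unique stationary state and prove its exponential stability. The main step is a $BV$ estimate, uniform in time, in a moving non-convex domain. It is obtained by carrying the stationary regularity method of Chen and Jin to the endpoint $p=1$.
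\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A solid body in a rarefied gas is moved by the molecules that strike it, and its motion changes the region available to the gas. This free boundary problem underlies the kinetic theory of friction, of gas damping and of thermal forces. The distribution $F(t,x,v)$ of the gas obeys the Boltzmann equation with the hard-sphere operator
\[
Q(F,G)=Q_+-Q_-=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\omega|\,[F(v_*')G(v')-F(v_*)G(v)]\,d\omega\,dv_*,
\]
where $v'=v-[(v-v_*)\cdot\omega]\omega$ and $v_*'=v_*+[(v-v_*)\cdot\omega]\omega$. The reference equilibrium is $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$.

Most rigorous results on the coupled problem neglect collisions between molecules. Caprino, Marchioro and Pulvirenti \cite{CMP} found the algebraic approach of a body to its terminal velocity in a free gas. Diffuse reflection was treated in \cite{ACMP,CS}, and a Lorentz gas in \cite{Ko}. Uniqueness is delicate even in these models; for a disk it was proved by Iatcenko and Sun \cite{IS}. For the Boltzmann equation, Duan and Zhang \cite{DZ} studied a slab with a wall in prescribed periodic motion. The closest earlier work is the recent paper of Chang, Duan and Liu \cite{CDL} on a free boundary problem with a diffusely reflecting wall. To our knowledge, the rigorous theory for a confined collisional gas is limited to the piston geometry, in which the moving wall is flat.

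A gas that surrounds a body occupies a non-convex domain. In a fixed domain, the $L^2$--$L^\infty$ theory of Guo \cite{G} and its non-isothermal version \cite{EGKM} need no regularity. To compare solutions in two different domains, however, one needs a derivative, and solutions in non-convex domains can be discontinuous \cite{K}. Guo, Kim, Tonon and Trescases \cite{GKTT} proved a $BV$ bound whose constant depends on time. Stationary and uniform-in-time derivative bounds were obtained in strictly convex domains, by Chen and Kim \cite{CK,CK2} for the Boltzmann equation and by Chen and Jin \cite{CJ} for the Vlasov--Poisson--Boltzmann system.

We adapt the method of \cite{CJ} to moving non-convex domains and obtain two results.
\begin{enumerate}
\item Global well-posedness and return to rest for free bodies.
\item Existence, uniqueness and stability of the stationary state for suspended bodies and non-isothermal walls.
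\end{enumerate}

\subsection{Basic setting}

Let $\Omega\subset\R^3$ be a bounded $C^2$ domain. Let $B_1,\dots,B_N\subset\Omega$ be disjoint closures of $C^2$ domains such that $D=\Omega\setminus\bigcup B_i$ is connected. The body $B_i$ has centre of mass $x_i$, positive mass and positive definite inertia tensor. Nearby configurations are labelled by translations and rotation vectors $q=(X_i,\theta_i)_{i\le N}\in\R^{6N}$. Choose $\chi_i\in C_c^\infty(\Omega)$ with disjoint supports and $\chi_i=1$ near $B_i$, and put
\[
\Phi^q(x)=x+\sum_i\chi_i(x)\big[X_i+(e^{\theta_i\times}-\mathrm{Id})(x-x_i)\big],\qquad W_p\circ\Phi^q=p\cdot\nabla_q\Phi^q\quad(p\in\R^{6N}).
\]
For small $q$, the map $\Phi^q$ is a diffeomorphism of $\R^3$ which is rigid near each body and is the identity near $\p\Omega$.

Given a motion $q(t)$, the gas occupies $D(t)=\Phi^{q(t)}(D)$, with outward normal $n$. The wall velocity is $u=W_{q'}$, and $c=v-u$ is the velocity relative to the wall. Set
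\[
\cO=\{t>0,\ x\in D(t)\},\qquad\Sigma=\{t>0,\ x\in\p D(t)\},
\]
and split $\gamma=\Sigma\times\R^3$ into $\gamma_\pm=\{\pm c\cdot n>0\}$ and $\gamma_0=\{c\cdot n=0\}$. The wall temperature $\Theta$ is a Lipschitz function on $\p D$, carried along by $\Phi^{q(t)}$. We write $\e_\Theta=\|\Theta-1\|_{W^{1,\infty}}$. The system is
\begin{equation}\label{sys}
\begin{cases}
\p_tF+v\cdot\nabla_xF=Q(F,F)&\text{in }\cO\times\R^3,\\[2pt]
F=\mu_\Theta(c)\int F\,(c\cdot n)_+\,dv&\text{on }\gamma_-,\\[2pt]
M(q)q''+\mathcal C(q)(q',q')+\kappa q=\mathfrak F,
\end{cases}
\end{equation}
where
\[
\mu_\Theta(c)=\frac{e^{-|c|^2/(2\Theta)}}{2\pi\Theta^2},\qquad
\mathfrak F\cdot p=\int_{\p D(t)}\int_{\R^3}(W_p\cdot c)(c\cdot n)F\,dv\,dS .
\]
The last line of \eqref{sys} is the Lagrangian form of the Newton--Euler equations. The kinetic energy of the bodies is $\frac12q'\cdot M(q)q'$, with $M$ smooth and positive definite, and $\mathcal C(q)$ is bilinear and smooth in $q$. The constant $\kappa\ge0$ is the stiffness of an elastic suspension, so that $\kappa=0$ describes free bodies.

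We write $F=\mu+\sqrt\mu f$, $w(v)=e^{|v|^2/8}$ and $\hat f(t,x,v)=f(t,\Phi^{q(t)}(x),v)$. The initial data are $(f,q,q')(0)=(f_0,q_0,p_0)$. Mass and volume are conserved, and we normalize
\begin{equation}\label{mass}
\iint_{D(0)\times\R^3}\sqrt\mu\,f_0\,dx\,dv=0 .
\end{equation}

\begin{definition}
A solution is a pair $(f,q)$ with $wf\in L^\infty$ and $q\in W^{2,\infty}(0,\infty)$ which satisfies \eqref{sys} and \eqref{mass}. The kinetic equation holds in integrated form along almost every characteristic segment in $\cO$, and initial and boundary values are limits along these segments. The solution is called small if
\[
\sup_t\big(\|wf(t)\|_{L^\infty}+|q(t)|+|q'(t)|\big)\le\e_1 .
\]
\end{definition}

We measure the regularity of a datum and the distance between two solutions by
\begin{align*}
\Lambda(f_0)&=\iint\jv w^{-1}\,d|\nabla_xf_0|,\\
\Delta(t)&=\|w^{-1}(\hat f_1-\hat f_2)(t)\|_{L^1(D\times\R^3)}+\kappa|q_1-q_2|(t)+|q_1'-q_2'|(t).
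\end{align*}
Here $\Lambda(f_0)=\infty$ if $\nabla_xf_0$ is not a measure. The positive constants $\e_0,\e_1,\lambda,C$ in the two theorems depend only on the vessel, the bodies and $\kappa$.

\subsection{Free bodies and well-posedness}

\begin{theorem}\label{thm1}
Let $\kappa=0$ and $\Theta\equiv1$. There are $\e_0,\e_1,\lambda,C$ such that the following holds for data satisfying \eqref{mass} and
\begin{equation}\label{data}
\|wf_0\|_{L^\infty}+|q_0|+|p_0|+\e_\Theta\le\e\le\e_0 .
\end{equation}

(a) There are a small solution and a configuration $q_\infty$ such that
\[
\|wf(t)\|_{L^\infty}+|q(t)-q_\infty|+|q'(t)|\le C\e e^{-\lambda t}.
\]
If $F(0)\ge0$, then $F\ge0$.

(b) If $\Lambda(f_0)<\infty$, there is no other small solution with these data, and
\[
\int_t^{t+1}\!\!\iint\jv w^{-1}\,d|\nabla_{t,x}f|\le C(\Lambda(f_0)+\e)e^{-\lambda t}.
\]

(c) If $(f_1,q_1)$ and $(f_2,q_2)$ are solutions as in (a) and $\Lambda=\Lambda(f_2(0))<\infty$, then
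\[
|q_1-q_2|(t)+e^{\lambda t/2}\Delta(t)\le Ce^{C\Lambda}\big(|q_1-q_2|(0)+\Delta(0)\big)\qquad(t\ge0).
\]
\end{theorem}

\begin{remark}
No convexity, symmetry or compatibility condition is assumed, and $\Lambda(f_0)$ need not be small. For instance, the theorem covers bodies set impulsively into slow motion in a gas at rest. The bodies stay near their initial positions and never touch. We do not claim uniqueness for data that are merely bounded.
\end{remark}

\subsection{Stationary problem and stability analysis}

\begin{theorem}\label{thm2}
Let $\kappa>0$. There are $\e_0,\e_1,\lambda,C$ such that the following holds if $\e_\Theta\le\e_0$.

(a) There is exactly one small time-independent solution $(f_s,q_s)$. It satisfies $\mu+\sqrt\mu f_s\ge0$ and
\[
\|wf_s\|_{L^\infty}+|q_s|+\Lambda(f_s)\le C\e_\Theta .
\]

(b) For data satisfying \eqref{mass} and \eqref{data} there is a small solution, with $F\ge0$ if $F(0)\ge0$. It is the only small solution if $\Lambda(f_0)<\infty$.

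(c) The distance from any small solution to $(f_s,q_s)$ satisfies $\Delta(t)\le Ce^{-\lambda t}\Delta(0)$.
\end{theorem}

\begin{remark}
The case $N=0$ is allowed. It shows that the stationary solutions of \cite{EGKM} have bounded variation in $x$ in every bounded $C^2$ domain, which also appears to be new. Convergence in (c) is measured in $L^1$ because the discontinuities of $f$ move with the bodies.
\end{remark}

\subsection{Main difficulties and proof strategy}

In \cite{CJ}, the difference of two solutions is driven by the difference of the electric fields times a derivative of one solution. This term is a perturbation because the derivative can be bounded without Gronwall's inequality. We follow the same plan, with the configuration of the bodies in the role of the field.

\begin{itemize}
\item \emph{Regularity uniform in time.} As in \cite{CJ}, we differentiate the Duhamel formula and integrate the grazing singularity in boundary coordinates. On long flights we exchange the spatial derivative for a velocity derivative, a device that goes back to \cite{CK}. The $W^{1,p}$ bound of \cite{CJ}, with $2<p<3$, needs convexity and a confining field. For $p=1$ the boundary measure cancels the singularity, and neither is needed. The new contribution is a jump across the grazing rays. We bound it by the area formula, instead of cutting out a tubular neighbourhood as in \cite{GKTT}.

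\item \emph{Diffuse reflection.} We treat $f$, its collision average and its wall flux as three unknowns. On short flights they are coupled by an almost nilpotent matrix. This closes both the $L^\infty$ and the $BV$ estimate.

\item \emph{Uniqueness and stability.} The source in the difference equation is a measure, so the $L^2$ argument of \cite{CJ} is unavailable. We use a linearization whose adjoint is the same system over the time-reversed motion. Its decay in $L^\infty$ then gives decay in $L^1$.
\end{itemize}

\subsection{Outline of the paper}

Section \ref{s2} contains the preliminaries. Section \ref{s3} treats the linear coupled system, Section \ref{s4} the $BV$ estimate, and Section \ref{s5} the comparison of two solutions. Theorem \ref{thm1} is proved in Section \ref{s6} and Theorem \ref{thm2} in Section \ref{s7}.

\subsection{Notation}

We write $y=(t,x)$, $\bv=(1,v)$ and $\p=\nabla_{t,x}$, so that $\bv\cdot\p$ is the transport operator. On $\Sigma$, the symbol $\p$ denotes the tangential gradient. We set $d\Sigma=dt\,dS$, $d\gamma=|c\cdot n|\,d\Sigma\,dv$ and $I_j=(j,j+2)$ for $j=0,1,\dots$. For a rate $\sigma\ge0$, a function $f$ and a function or measure $g$, let
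\[
\|f\|_\infty=\operatorname*{ess\,sup}e^{\sigma t}w|f|,\qquad
\|g\|_1=\sup_j\int_{t\in I_j}e^{\sigma t}w^{-1}\,d|g|,\qquad[f]=\|\jv\p f\|_1 .
\]
The first norm includes the boundary values of $f$ when it has them. The corresponding norms on $\gamma$, with the measure $d\gamma$, are $|\cdot|_\infty$ and $|\cdot|_1$. For functions of $y\in\Sigma$ or of $t$ alone we omit $w$ and use $d\Sigma$ or $dt$. Finally,
\[
[z]=|\p z|_1\quad\text{for $z$ on $\Sigma$},\qquad|q|_\sigma=\big|\,\kappa|q|+|q'|+|q''|\,\big|_\infty .
\]

\section{Preliminary}\label{s2}

In Sections \ref{s2}--\ref{s4} the geometry is generated by a given motion $\bar q$ with $\|\bar q\|_{W^{2,\infty}}\le\e_*\ll1$. Constants are uniform in $\bar q$. All statements also hold on finite time intervals, with constants independent of the length. The number $\nu_0$ is the constant in Lemma \ref{lem:coll}, and $0\le\sigma\le\nu_0/4$.

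\subsection{Estimates for the characteristics}

Let $d_0\in C^2(\R^3)$ have bounded derivatives, be positive in $D$ and negative outside $\bar D$, and equal the signed distance near $\p D$. Then $d(t,\cdot)=d_0\circ(\Phi^{\bar q(t)})^{-1}$ is $C^{1,1}$ in $y$, and
\begin{equation}\label{d}
\bv\cdot\p d=-c\cdot n\ \text{ on }\Sigma,\qquad|\bv\cdot\p d|\lesssim\jv,\qquad|(\bv\cdot\p)^2d|\lesssim\jv^2 .
\end{equation}
By Rolle's theorem,
\begin{equation}\label{chord}
y,\ y+s\bv\in\Sigma,\ s>0\quad\Longrightarrow\quad|c\cdot n|\lesssim s\jv^2\ \text{ at both points}.
\end{equation}

Let $\cP$ be either $\cO\times\R^3$, with $d\cP=dy\,dv$ and $\iota=1$, or $\gamma_+$, with $d\cP=d\gamma$ and $\iota=c\cdot n$. On $\cP$ define
\[
\tau=\sup\{s:\ y-s'\bv\in\cO\text{ for }0<s'<s\}\le t,\qquad y_b=y-\tau\bv ,
\]
and the singular set
\[
\fS=\{(y,v)\in\cP:\ (y_b,v)\in\mathcal G\},\qquad\mathcal G=\gamma_0\cup(\{0\}\times\p D(0)\times\R^3).
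\]
The set $\mathcal G$ is a finite union of locally Lipschitz images of subsets of $\R^5$. For $\gamma_0$, use coordinates for $y_0\in\Sigma$ and write $v=u(y_0)+v_1e_1(y_0)+v_2e_2(y_0)$, where $e_1,e_2$ is a Lipschitz orthonormal tangent frame. The differential of this parametrization is $O(\jv)$. In particular, almost every line avoids $\mathcal G$.

For fixed $v$, the map $(y_0,s)\mapsto y_0+s\bv$ on $\Sigma\times\R$ has Jacobian $|c\cdot n|$. Hence on the maximal segments in $\cO$,
\begin{equation}\label{cov}
dy\,dv=d\gamma\,ds ,
\end{equation}
where $d\gamma$ may be evaluated at either endpoint, and is replaced by $dx\,dv$ at an endpoint with $t=0$. The map from one endpoint to the other is injective and preserves these measures.

\begin{lemma}\label{lem:sing}
The function $\tau$ is lower semicontinuous on $\cP$. The set $\fS$ is relatively closed, and $\tau$ is $C^1$ off $\fS$. There, either $\tau=t$ locally, or $\tau<t$ and
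\begin{equation}\label{dtau}
\p\tau=\frac{\p d}{\bv\cdot\p d}(y_b),\qquad\nabla_v\tau=-\tau\frac{\nabla_xd}{\bv\cdot\p d}(y_b).
\end{equation}
Let $\varpi=\jv^mw^{-2}e^{-\nu_0\tau/2}$, and let $\mathcal H$ be the Hausdorff measure of codimension one in $\cP$. Then, uniformly in $j$,
\begin{equation}\label{sing}
\int_{t\in I_j}\varpi\Big(1+\frac{\mathbf 1_{\tau<t}}{|c\cdot n|(y_b,v)}\Big)d\cP+\int_{\fS\cap\{t\in I_j\}}\varpi\,\iota\,d\mathcal H\le C_m .
\end{equation}
\end{lemma}

\begin{proof}
A compact part of the open backward segment stays in $\cO$ under perturbation. On $\gamma_+$, the part near $y$ does so by transversality. This gives semicontinuity. Off $\fS$, the segment ends either inside $D(0)$ or transversally on $\Sigma$. Both conditions are open, and \eqref{dtau} follows from the implicit function theorem for $d(y-\tau\bv)=0$.

In the first integral use \eqref{cov} at $y_b$. The density of $d\gamma$ cancels the denominator, and $e^{-\nu_0\tau/2}$ makes the time integrals converge.

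For the second integral let $\omega\mapsto(y_0,v)$ parametrize $\mathcal G$. If $\cP=\cO\times\R^3$, then $\fS$ is covered by the map $(\omega,s)\mapsto(y_0+s\bv,v)$, with $s=\tau$. Its differential is $O((1+s)\jv)$.

If $\cP=\gamma_+$, then $\fS$ is covered by $\omega\mapsto(y_0+s(\omega)\bv,v)$. Here $s(\omega)=\tau$ is the first positive zero of $d(y_0+s\bv)$, and we keep only those $\omega$ for which it exists and is simple. The simple zeros lie on countably many $C^1$ graphs over $(y_0,v)$. So, on each of countably many disjoint sets, $s$ agrees with a locally Lipschitz function whose gradient there is $O((1+s)\jv/\iota)$. The differential of the covering map is a matrix of size $O((1+s)\jv)$ plus the rank-one matrix $(\bv,0)\otimes\nabla s$. Every minor is affine in the rank-one term, so the Jacobian is $O((1+s)^5\jv^6/\iota)$.

In both cases $\iota$ times the Jacobian grows polynomially in $s$ and $v$. The area formula and the decay of $\varpi$ give \eqref{sing}.
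\end{proof}

We also use a classical trace multiplier; see \cite{M}. Let $\rho(v)\ge0$, and let $G\ge0$ have bounded variation on almost every segment. Integrating $\bv\cdot\p\big(G\rho\jv^{-2}\,\bv\cdot\p d\big)$ and using \eqref{d}, we obtain for an interval $I$ of length at most $2$
\begin{equation}\label{trace}
\int_{\gamma\cap\{t\in I\}}\frac{|c\cdot n|}{\jv^2}\rho G\,d\gamma\lesssim\sup_{t\in I}\iint\rho G(t)+\int_{t\in I}\frac{\rho}{\jv}\,d|\bv\cdot\p G| .
\end{equation}

\subsection{Properties of the collision operators}

Let $\Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g)$ and $Lf=-\Gamma(f,\sqrt\mu)-\Gamma(\sqrt\mu,f)$. Let $\mathbf P$ be the orthogonal projection onto $\operatorname{span}\{1,v,|v|^2\}\sqrt\mu$.

\begin{lemma}[\cite{Gl,G,CK}]\label{lem:coll}
We have $L=\nu-K$ with $\nu_0\jv\le\nu\lesssim\jv$, $|\nabla\nu|\lesssim1$ and $\langle Lf,f\rangle\gtrsim\|\sqrt\nu(1-\mathbf P)f\|_{L^2_v}^2$. The kernel $\mathbf k$ of $K$ is symmetric, $\int|\nabla_v\mathbf k(v,v_*)|dv_*$ is locally bounded, and for some $\varrho>0$
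\[
|\mathbf k(v,v_*)|\frac{w(v)}{w(v_*)}\lesssim\frac{e^{-\varrho|v-v_*|^2}}{|v-v_*|}.
\]
The last bound also holds for the gain part $K_+$ of $K$.
\end{lemma}

Consequently $K$ is bounded for $\|\cdot\|_\infty$, $\|\cdot\|_1$ and $[\,\cdot\,]$, and on $L^2_v$. Moreover,
\begin{equation}\label{KL2}
|Kf(v)|\lesssim\|f\|_{L^2_v},\qquad|wKf(v)|\lesssim\|wf\|_{L^2_v}.
\end{equation}
Since $\mu^{-1/2}w^{-1}$ is a constant multiple of $w$, conservation of energy in a collision gives
\begin{equation}\label{Gam}
\|\nu^{-1}\Gamma(f,g)\|_\infty\lesssim\|wf\|_{L^\infty}\|g\|_\infty,\quad
\|\Gamma(f,g)\|_1\lesssim\|wf\|_{L^\infty}\|\nu g\|_1,\quad
\|\p\Gamma(f,f)\|_1\lesssim\|wf\|_{L^\infty}[f].
\end{equation}
The first two bounds also hold for $\Gamma(g,f)$, and for the gain and loss parts separately. They are pointwise in $y$, so the third follows by taking difference quotients.

\subsection{Transport operators}

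For a bounded Lipschitz function $\beta(s)$, define on $\cP$
\begin{gather*}
\cI f_0=\mathbf 1_{\tau=t}\,e^{-\nu t}f_0(x-tv,v),\qquad
\cJ_\beta r=\mathbf 1_{\tau<t}\,\beta(\tau)e^{-\nu\tau}r(y_b,v),\\
\cT_\beta S=\int_0^\tau\beta(s)e^{-\nu s}S(y-s\bv,v)\,ds .
\end{gather*}
We omit the index if $\beta=1$. Given $\eta\in(0,1)$, choose a smooth $\beta_<$ with $\mathbf 1_{s\le\eta}\le\beta_<\le\mathbf 1_{s\le2\eta}$, and put $\beta_>=1-\beta_<$. This splits $\cT=\cT_<+\cT_>$ and $\cJ=\cJ_<+\cJ_>$ into short and long flights. The long parts vanish for $|v|>\operatorname{diam}\Omega/\eta$. Constants that depend on $\eta$ are written $C_\eta$.

A \emph{profile} is a function $\varphi$ on $\gamma$ with $|\varphi|+|\p\varphi|+|\nabla_v\varphi|\lesssim e^{-|v|^2/5}$. For a profile $\psi$, set
\[
Zf=\int\psi f\,(c\cdot n)_+\,dv .
\]
From the definitions, and from \eqref{chord} for the last bound,
\begin{equation}\label{sup}
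\begin{gathered}
\|\cI f_0\|_\infty\lesssim\|wf_0\|_{L^\infty},\quad\|\cT_\beta S\|_\infty\lesssim\|S/\nu\|_\infty,\quad\|\cJ_\beta r\|_\infty\lesssim|r|_\infty,\quad|Zf|_\infty\lesssim\|f\|_\infty,\\
\|\cT_<S\|_\infty\lesssim\eta\|S\|_\infty,\qquad|Z\cJ_<r|_\infty\lesssim\eta|r|_\infty .
\end{gathered}
\end{equation}

\section{A priori $L^2$--$L^\infty$ and $L^1$ estimates}\label{s3}

Let $M_0=M(0)$ and
\begin{align*}
Pf&=\sqrt{2\pi\mu(c)}\int f\sqrt{\mu(c)}\,(c\cdot n)_+\,dv,&\ell_p&=(W_p\cdot c)\sqrt{\mu(c)},\\
\cF[f]\cdot p&=\int_{\p D(t)}\int\ell_pf\,(c\cdot n)\,dv\,dS,&\Pi f&=\sqrt\mu\iint_{D(t)\times\R^3}\sqrt\mu f .
\end{align*}
On $L^2(\gamma_+)$ the operator $P$ is an orthogonal projection, and $Pf$ has the same norm on $\gamma_-$ as on $\gamma_+$. We study the linear system for $(f,q)$, with $p=q'$,
\begin{equation}\label{lin}
\begin{cases}
(\bv\cdot\p+L+\Pi)f=g&\text{in }\cO\times\R^3,\\
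f=Pf+(1-P)\ell_p+r&\text{on }\gamma_-,\\
M_0q''+\kappa q=\cF[f]+a .
\end{cases}
\end{equation}
The unknown $q$ is distinct from the motion $\bar q$ of the domain. The term $\Pi$ damps the total mass and will vanish for solutions of \eqref{sys}.

If $wf_0$, $wg/\nu$, $wr$ and $a$ are bounded, then \eqref{lin} has a unique solution with $wf$ bounded on bounded time intervals. Indeed, on $[0,\eta]$ all flights are short. The system consists of
\[
f=\cI f_0+\cT(Kf-\Pi f+g)+\cJ(Pf+(1-P)\ell_p+r)
\]
and the integrated equations for $q$ and $p$. By \eqref{sup}, one application of the linear part of this map makes $Pf$, $q$ and $p$ of relative size $O(\eta)$. Its square therefore has norm $O(\eta)$. We solve by contraction and repeat.

\begin{lemma}\label{lem:L2}
Let $E=\|f(t)\|_{L^2}^2+p\cdot M_0p+\kappa|q|^2$, and let $\cN_j$ be the supremum of $|wg/\nu|$, $|wr|$ and $|a|$ over $t\in I_j$. Then
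\begin{equation}\label{window}
\sup_{I_j}E+\int_{\gamma_-\cap\{t\in I_j\}}|Pf|^2d\gamma\lesssim E(j)+\cN_j^2 .
\end{equation}
If $\e_*$ is small, there is $\theta<1$ such that $E(j+1)^{1/2}\le\theta E(j)^{1/2}+C\cN_j$.
\end{lemma}

\begin{proof}
By oddness in $c$, we have $\int\ell_p\ell_{p^*}(c\cdot n)dv=0$ for all $p,p^*$. So the boundary term of the gas and the power $p\cdot\cF[f]$ combine into $-\frac12\iint(f-\ell_p)^2(c\cdot n)$. With $|\cdot|_\pm$ denoting the $L^2(\gamma_\pm)$ norms at time $t$,
\begin{equation}\label{energy}
\tfrac12E'+\langle(L+\Pi)f,f\rangle+\tfrac12|(1-P)(f-\ell_p)|_+^2=\langle g,f\rangle+a\cdot p+\langle P(f-\ell_p),r\rangle_-+\tfrac12|r|_-^2 .
\end{equation}
Apply \eqref{trace} with $G=f^2$ and $\rho=1$, and keep only $\gamma_-$. Since $Pf$ is a multiple of $\sqrt{\mu(c)}$, the boundary condition gives $\int_{I_j}|Pf|_-^2\lesssim\sup_{I_j}E+\cN_j^2$. Together with \eqref{energy} and Young's inequality, this proves \eqref{window}.

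By linearity and \eqref{window}, it suffices to prove the last claim for $j=0$ and zero sources. We argue by compactness, in the spirit of \cite{G}. If the claim fails, there are motions $\bar q_i\to0$ in $W^{2,\infty}$ and solutions with $E_i(0)=1$ and $E_i(1)\to1$. Then $E_i\to1$ uniformly on $[0,1]$, and the time integral of the dissipation in \eqref{energy} tends to zero. Thus $(1-\mathbf P)f_i\to0$ and $\Pi f_i\to0$ in $L^2$, and
\begin{equation}\label{bdlim}
f_i=\ell_{p_i}+\alpha_i(y)\sqrt{\mu(c)}+o(1)\quad\text{in }L^2(\gamma).
\end{equation}
By \eqref{window}, $\alpha_i$ and $p_i'$ are bounded in $L^2$. Along a subsequence, $\hat\alpha_i\rightharpoonup\alpha$, while $p_i\to p$ and $\kappa q_i\to\kappa q$ uniformly.

Write $\mathbf P\hat f_i=(\rho_i+b_i\cdot v+\vartheta_i|v|^2)\sqrt\mu$ and $U_i=(\rho_i,b_i,\vartheta_i)$. The coefficients of the pulled-back weak formulation converge uniformly to those of $\bv\cdot\p$. Testing with polynomials of degree at most three times $\sqrt\mu$, we find that
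\begin{equation}\label{macro}
\nabla_x\vartheta_i,\qquad\p_t\vartheta_i\,\mathrm{Id}+\nabla_x^{\rm sym}b_i,\qquad\p_tb_i+\nabla_x\rho_i,\qquad\p_t\rho_i
\end{equation}
tend to zero in $H^{-1}((0,1)\times D)$. Second derivatives of a vector field are combinations of first derivatives of its symmetric gradient. Hence the first two expressions give $\nabla_x^2b_i\to0$ in $H^{-2}$, and the last two give $\p_t^2b_i\to0$ in $H^{-2}$. So $\p^3b_i\to0$ in $H^{-3}$. The two middle expressions then control $\p_t^3\vartheta_i$ and $\nabla_x^3\rho_i$, and therefore $\p^3U_i\to0$ in $H^{-3}$.

On a bounded Lipschitz domain, Ne\v cas' inequality \cite{N} states that
\[
\|U\|_{H^{-m}}\lesssim\|\p U\|_{H^{-m-1}}+\|U\|_{H^{-m-1}},\qquad m=0,1,2.
\]
It follows that $\|U\|_{L^2}\lesssim\|\p^3U\|_{H^{-3}}+\|U\|_{H^{-1}}$. Thus a subsequence of $U_i$ converges strongly in $L^2$ to a polynomial $(\rho,b,\vartheta)$ for which the expressions \eqref{macro} vanish.

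Passing to the limit in Green's formula and using \eqref{bdlim}, we get $\rho=\alpha$, $b=W_p$ and $\vartheta=0$ on $\p D$. Hence $\vartheta=0$. Then $b(t,\cdot)$ is a rigid field vanishing on $\p\Omega$, so $b=0$ and $p=0$. Next, $\rho$ is constant, and it is zero because $\Pi f_i\to0$. Therefore $\alpha=0$ and $\cF[f_i]\rightharpoonup0$, and the equation of motion gives $\kappa q=0$. We conclude that $\int_0^1E_i\to0$, a contradiction.
\end{proof}

Fix $\e_*$ as in the lemma, and $\lambda\in(0,\frac12)$ with $8\lambda\le\nu_0$ and $e^{2\lambda}\theta<1$.

\begin{proposition}\label{prop:inf}
For $0\le\sigma\le2\lambda$, the solution of \eqref{lin} satisfies
\[
\|f\|_\infty+|q|_\sigma\lesssim\cN:=\|wf_0\|_{L^\infty}+\kappa|q(0)|+|p(0)|+\|g/\nu\|_\infty+|r|_\infty+|a|_\infty .
\]
\end{proposition}

\begin{proof}
We work on a finite time interval, so that all norms are finite. Put $k=Kf$ and $Pf=z\varphi$, where $z=Zf$, $\psi=\sqrt{\mu(c)}$ and $\varphi=\sqrt{2\pi}\,\psi$. Lemma \ref{lem:L2} gives
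\begin{equation}\label{L2dec}
E(t)^{1/2}\lesssim\cN e^{-\sigma t},\qquad\|z\|_{L^2(\Sigma\cap\{t\in I_j\})}\lesssim\cN e^{-\sigma j}.
\end{equation}
Hence $f=f^0+\cT k+\cJ(z\varphi)$ with $\|f^0\|_\infty\lesssim\cN$, and by \eqref{sup}
\begin{align*}
\|k\|_\infty&\lesssim\cN+\eta\|k\|_\infty+|z|_\infty+\|K\cT_>k\|_\infty,\\
|z|_\infty&\lesssim\cN+\eta\|k\|_\infty+\eta|z|_\infty+|Z\cT_>k|_\infty+|Z\cJ_>(z\varphi)|_\infty .
\end{align*}
Fix $y$. By \eqref{KL2} and the substitution $v\mapsto x-sv$,
\[
\|\cT_>k(y,\cdot)\|_{L^2_v}\lesssim\eta^{-3/2}\int_0^te^{-\nu_0s}\|f(t-s)\|_{L^2}\,ds .
\]
The map $v\mapsto y_b=(t',x')\in\Sigma$ has the inverse $v=(x-x')/(t-t')$, so $dv=(t-t')^{-3}|c\cdot n|\,d\Sigma(y_b)$. Thus
\[
\|\cJ_>(z\varphi)(y,\cdot)\|_{L^2_v}^2\lesssim\eta^{-3}\int_{\Sigma\cap\{t'<t\}}e^{-2\nu_0(t-t')}|z|^2\,d\Sigma .
\]
The long parts have bounded support in $v$. By \eqref{KL2} and \eqref{L2dec}, the three long terms are at most $C_\eta\cN$. Taking $\eta$ small bounds $k$ and $z$, and hence $f$. The equation of motion bounds $q''$.
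\end{proof}

For the next estimate recall two facts on slicing \cite[Theorems 3.103 and 3.108]{AFP}. The total variation of $\bv\cdot\p f$ is the integral of the variations of $f$ on the lines of direction $\bv$. If $f(\cdot,v)\in BV$, its one-sided limits on almost every such line agree with its $BV$ traces.

\begin{proposition}\label{prop:L1}
Let $0\le\sigma\le\lambda$. Suppose that $wf$ is bounded and that $(f,q)$ satisfies \eqref{lin} on $(0,T)$, where $g$ may be a measure. Then, with all norms restricted to $t<T$,
\begin{multline*}
\operatorname*{ess\,sup}_te^{\sigma t}\big(\|f(t)/w\|_{L^1}+\kappa|q|+|p|\big)+\|\nu f\|_1+|f|_1\\
\lesssim\|f_0/w\|_{L^1}+\kappa|q(0)|+|p(0)|+\|g\|_1+|r|_1+|a|_1 .
\end{multline*}
\end{proposition}

\begin{proof}
Fix $t_1<T$ and data at time $t_1$ with $\|wf^*\|_{L^\infty}+\kappa|q^*|+|p^*|\le1$. Define $(f^*,q^*)$ on $(0,t_1)$, with $p^*=(q^*)'$, by requiring that $(f^*(t_1-t,x,-v),q^*(t_1-t))$ solve \eqref{lin} with zero sources over the motion $\bar q(t_1-t)$. The reversal changes the signs of both $c$ and $p^*$, so it preserves $\ell_{p^*}$ and $\cF$. Thus
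\begin{gather*}
(-\bv\cdot\p+L+\Pi)f^*=0,\qquad M_0(q^*)''+\kappa q^*=\cF[f^*],\\
f^*-\ell_{p^*}=\sqrt{2\pi\mu(c)}\int(f^*-\ell_{p^*})\sqrt{\mu(c)}\,(c\cdot n)_-\,dv\quad\text{on }\gamma_+ .
\end{gather*}
By Proposition \ref{prop:inf}, $w|f^*|+\kappa|q^*|+|p^*|\lesssim e^{-2\lambda(t_1-t)}$. On almost every segment $f^*$ is Lipschitz and obeys this bound everywhere, so it can be paired with $g$.

Let $Y=\langle f,f^*\rangle+p\cdot M_0p^*+\kappa q\cdot q^*$, and integrate by parts on each segment. The boundary terms in $Y'$ add up to $-\iint(f-\ell_p)(f^*-\ell_{p^*})(c\cdot n)$. By the two boundary conditions, the diffuse contributions of $\gamma_+$ and $\gamma_-$ cancel. Hence
\[
Y(t_1)-Y(0)=\int_{t<t_1}f^*\,dg+\int_0^{t_1}a\cdot p^*\,dt+\int_{\gamma_-\cap\{t<t_1\}}r\,(f^*-\ell_{p^*})\,d\gamma .
\]
Sum over the windows $I_j$ and take the supremum over the data at $t_1$. This bounds the first term of the statement.

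Next apply \eqref{trace} with $G=|f|$ and $\rho=w^{-1}$. It bounds $|Pf|_1$, and hence the norm of $f$ on $\gamma_-$. Finally, integrate
\[
\bv\cdot\p|f|+\nu|f|\le|g|+|Kf|+|\Pi f|
\]
against $w^{-1}$ over each window. This bounds $\|\nu f\|_1$ and the norm on $\gamma_+$.
\end{proof}

\section{A priori $BV$ estimate}\label{s4}

\subsection{Regularity of the transport operators}

\begin{lemma}\label{lem:BV}
Let $\varphi$ be a profile and $\beta\in\{1,\beta_<\}$. Then
\begin{align}
[\cI f_0]+[Z\cI f_0]&\lesssim\Lambda(f_0)+\|wf_0\|_{L^\infty},\label{b1}\\
[\cT_\beta S]+[Z\cT_\beta S]&\lesssim\|\p S\|_1+C_\eta\|S/\nu\|_\infty,\label{b2}\\
[\cJ(z\varphi)]+[Z\cJ(z\varphi)]&\lesssim[z]+|z|_\infty,\label{b3}\\
[\cT_<S]&\lesssim\eta[S]+C_\eta\|S/\nu\|_\infty,\label{b4}\\
[\cJ_<(z\varphi)]+[Z\cJ_<(z\varphi)]&\lesssim\eta[z]+C_\eta|z|_\infty .\label{b5}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Step 1. Reduction.} Pull the datum back to the fixed domain, extend it by reflection, truncate it in $v$ and mollify. This gives locally Lipschitz data which converge almost everywhere, and it increases the right-hand sides by at most a fixed factor. Total variation is lower semicontinuous, so we may assume that the datum is Lipschitz on bounded sets. Let $H$ be $\cI f_0$, $\cT_\beta S$ or $\cJ_\beta(z\varphi)$, regarded on either choice of $\cP$. Let $A$ be $\|wf_0\|_{L^\infty}$, $\|S/\nu\|_\infty$ or $|z|_\infty$, respectively.

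\textbf{Step 2. The derivative off $\fS$.} By Lemma \ref{lem:sing}, $H$ is locally Lipschitz off $\fS$, and
\begin{align*}
|\p\cI f_0|&\lesssim\jv\,\cI(|\nabla_xf_0|+|f_0|),\\
|\p\cT_\beta S|&\le\cT_\beta|\p S|+e^{-\nu\tau}|S(y_b,v)|\,|\p\tau|,\\
|\p\cJ_\beta(z\varphi)|&\lesssim\mathbf 1_{\tau<t}\frac{\jv e^{-\nu\tau}e^{-|v|^2/5}}{|c\cdot n|(y_b,v)}\big(\beta(\tau)|\p z|+C_\eta|z|\big)(y_b).
\end{align*}
We integrate over a window against $e^{\sigma t}\jv w^{-1}dy\,dv$ in the interior, and against $e^{\sigma t}w^{-1}d\gamma$ on $\gamma_+$. By \eqref{sing}, the terms without a derivative of the datum contribute at most $C_\eta A$.

For the other terms use \eqref{cov}. In the interior, $\int_0^\infty\jv e^{-(\nu-\sigma)s}ds\lesssim1$ absorbs one velocity weight. The same exponential makes the contributions of earlier windows summable. In the third line the denominator cancels against the density of $d\gamma$. We obtain $\Lambda(f_0)$, $\|\p S\|_1$ and $[z]$, respectively.

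Now let $\beta=\beta_<$. In the interior, the integration along the segment has length at most $2\eta$, which gives $\eta[S]$ and $\eta[z]$. On $\gamma_+$, \eqref{chord} restricts the velocity integral at $y_b$ in the third line to $|c\cdot n|\lesssim\eta\jv^2$. This also gives $\eta[z]$.

\textbf{Step 3. The jump.} This step applies to every bounded Lipschitz $\beta$. By \eqref{dtau} and \eqref{sing}, the pointwise gradient of $H$ in $(y,v)$ is locally integrable on $\cP$, and the closed set $\fS$ has locally finite $\mathcal H$-measure. A bounded function which is $W^{1,1}$ off such a set belongs to $SBV$, and its jump set lies in that set up to a null set \cite[Proposition 4.4]{AFP}. So the singular part of the gradient of $H$ is bounded by its local oscillation times $\mathcal H|_\fS$.

Since $\tau$ is lower semicontinuous, flight times below $\tau(y,v)$ contribute continuously at a point $(y,v)\in\fS$. The oscillation at this point is therefore at most $C\sup|\beta|\,Ae^{-\sigma t}w^{-1}e^{-\nu_0\tau/2}$. By \eqref{sing}, the singular part contributes $O(A\sup|\beta|)$ to the integrals of Step 2.

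\textbf{Step 4. The flux.} We have
\begin{equation}\label{flux}
\p ZH=\int\psi(c\cdot n)_+\,\p H+\int H\,\p\big(\psi(c\cdot n)_+\big)\,dv .
\end{equation}
To justify this, replace $(c\cdot n)_+$ by $(c\cdot n-\delta)_+$ and let $\delta\downarrow0$. The first term is controlled by the estimates on $\gamma_+$, since $|\psi|\lesssim w^{-1}$. The second is $O(Ae^{-\sigma t})$.
\end{proof}

After averaging in velocity, long flights require no derivative of the datum.

\begin{lemma}\label{lem:long}
If $H=\cT_>Kf+\cJ_>(z\varphi)$, then $[KH]+[ZH]\le C_\eta(\|f\|_\infty+|z|_\infty)$.
\end{lemma}

\begin{proof}
Mollify $f$ and $z$ in $y$, and normalize $\|f\|_\infty+|z|_\infty=1$. Only $|v|\le\operatorname{diam}\Omega/\eta$ matters. There $S=Kf$ and $\nabla_vS$ are bounded by $C_\eta e^{-\sigma t}$, by Lemma \ref{lem:coll}.

Let $\xi=(\xi_0,\xi')$ be a bounded continuous vector field in $y$, tangent to $\Sigma$ if $\cP=\gamma_+$. Put $\zeta=\xi'-\xi_0v$ and $\mathcal Z=\xi\cdot\p+\tau^{-1}\zeta\cdot\nabla_v$. Off $\fS$, \eqref{dtau} gives
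\begin{equation}\label{comm}
\mathcal Z\tau=\xi_0,\qquad\mathcal Zy_b=0 ,
\end{equation}
and these identities also hold where $\tau=t$.

Let $h(s,v)=\beta_>(s)e^{-\nu s}$ and $S^\flat=S(y-s\bv,v)$. Then
\[
(\xi\cdot\p S)^\flat=-\xi_0\p_sS^\flat-s^{-1}\zeta\cdot\nabla_v(S^\flat)+s^{-1}\zeta\cdot(\nabla_vS)^\flat .
\]
Insert this in the derivative of $\cT_>S$. Integrate the first term by parts in $s$, and take $\nabla_v$ outside the integral in the second. The terms at $s=\tau$ add up to $hS^\flat(\mathcal Z\tau-\xi_0)=0$. Hence, off $\fS$,
\[
\xi\cdot\p\cT_>S=-\nabla_v\cdot\big(\zeta\,\cT_{\beta_>/s}S\big)+\int_0^\tau\Big\{\Big[\xi_0\p_sh+\nabla_v\cdot\frac{h\zeta}s\Big]S^\flat+\frac hs\,\zeta\cdot(\nabla_vS)^\flat\Big\}ds ,
\]
and the integral is bounded by $C_\eta e^{-\sigma t}$. For $H'=\cJ_>(z\varphi)$ we have, off $\fS$,
\[
\xi\cdot\p H'=-\nabla_v\cdot\big(\zeta\,\cJ_{\beta_>/s}(z\varphi)\big)+H'\,\nabla_v\cdot(\zeta/\tau)+\mathcal ZH' .
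\]
By \eqref{comm}, $\mathcal ZH'$ contains no derivative of $z$. The last two terms are thus controlled by \eqref{dtau} and \eqref{sing}.

Step 3 of the previous proof, with the weights $\beta_>$ and $\beta_>/s$, bounds the singular parts on $\fS$. Therefore, in distributions on $\cP$,
\[
\xi\cdot\p H=\nabla_v\cdot V+G .
\]
Here $V$ and $G$ have bounded support in $v$, $|V|\le C_\eta e^{-\sigma t}$, and $G$ is a measure with $\|G\|_1\le C_\eta$ in the interior and $|G|_1\le C_\eta$ on $\gamma_+$. Apply $K$, or insert this identity in \eqref{flux}, and move $\nabla_v$ onto $\mathbf k$ or onto $\psi(c\cdot n)_+$. Lemma \ref{lem:coll} completes the proof.
\end{proof}

\subsection{The nonlinear problem over a given motion}\label{s42}

Let $\cR f=\varphi Zf$ with the profiles $\varphi=\mu_\Theta(c)/\sqrt{\mu(v)}$ and $\psi=\sqrt{\mu(v)}$. The boundary condition in \eqref{sys} reads $f=\cR f+\cR\sqrt\mu-\sqrt\mu$. The \emph{frozen problem over $\bar q$} is \eqref{lin} with
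\begin{equation}\label{frozen}
\begin{gathered}
g=\Gamma(f,f),\qquad r=(\cR-P)f+r_0,\qquad r_0=\cR\sqrt\mu-\sqrt\mu-(1-P)\ell_{\bar q'},\\
a=M_0M(\bar q)^{-1}\big(\mathfrak F-\kappa\bar q-\mathcal C(\bar q)(\bar q',\bar q')\big)+\kappa\bar q-\cF[f].
\end{gathered}
\end{equation}
Here $\mathfrak F$ is computed from $\mu+\sqrt\mu f$ and the motion $\bar q$. We do not impose \eqref{mass} on this problem.

A solution of \eqref{sys} and \eqref{mass} solves the frozen problem with $\bar q=q$. Conversely, suppose $q=\bar q$. Then the last two equations of \eqref{sys} hold, and no mass crosses the walls. So $\mathcal M=\iint\sqrt\mu f$ satisfies $\mathcal M'=-|D|\mathcal M$. Under \eqref{mass} we get $\Pi f=0$, and $(f,q)$ solves \eqref{sys}.

We record the size of the remainders. Let $\bar\e=\|\bar q\|_{W^{2,\infty}}+\e_\Theta$.
\begin{enumerate}
\item[(R1)] The kernel of $\cR-P$ with respect to the flux measure is $O(\bar\e)e^{-(|v|^2+|v_*|^2)/5}$.

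\item[(R2)] The term $r_0$ is a smooth function of $(u,n,\Theta,v)$ whose derivatives are $O(e^{-|v|^2/5})$. At $u=0$, $\Theta=1$, both $r_0$ and $\nabla_ur_0$ vanish. Indeed, for $\Theta=1$, each of $\cR\sqrt\mu-\sqrt\mu$ and $(1-P)\ell_{\bar q'}$ equals $(u\cdot v-\sqrt{\pi/2}\,u\cdot n)\sqrt\mu$ to first order in $u$.

\item[(R3)] We have $a=a_0+\iint a_1f\,(c\cdot n)\,dv\,dS$, with $a_0$ and $a_1$ smooth in $(\bar q,\bar q')$. Here $|a_1|\lesssim\bar\e e^{-|v|^2/5}$ and $|a_0|\lesssim\kappa|\bar q|^2+|\bar q'|^2$, and the gradient of $a_0$ is $O(\kappa|\bar q|+|\bar q'|)$. This follows from $\int(W_p\cdot c)(c\cdot n)\mu\,dv=W_p\cdot n+(W_p\cdot u)(u\cdot n)$ and $\int W_p\cdot n\,dS=0$.
\end{enumerate}

From now on, $\sigma_0=\lambda$ in the setting of Theorem \ref{thm1} and $\sigma_0=0$ in that of Theorem \ref{thm2}. For data satisfying \eqref{data}, let
\[
\mathcal K=\{\bar q:\ \bar q(0)=q_0,\ \bar q'(0)=p_0,\ |\bar q|_{\sigma_0}\le C_0\e\}.
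\]
For large $C_0$ this set contains $q_0+te^{-t}p_0$. In both settings its elements satisfy $\|\bar q\|_{W^{2,\infty}}\lesssim C_0\e$.

\begin{proposition}\label{prop:frozen}
Let $\sigma=\sigma_0$. There is $C_0$ such that, for small $\e_0$ and every $\bar q\in\mathcal K$, the frozen problem with data $(f_0,q_0,p_0)$ has a unique solution with $\|f\|_\infty+|q|_\sigma\le C_0\e$. It satisfies
\begin{equation}\label{BV}
[f]\lesssim\Lambda(f_0)+\e .
\end{equation}
\end{proposition}

\begin{proof}
On the ball $\|f\|_\infty\le C_0\e$, the sources \eqref{frozen} have size $O(C_0^2\e^2)$ and Lipschitz constant $O(C_0\e)$ in the norms of Proposition \ref{prop:inf}. This follows from \eqref{Gam} and (R1)--(R3). The contraction principle gives the first assertion.

We prove \eqref{BV} by an iteration, so that no regularity of $f$ is assumed in advance. Put $k=Kf$, $z=Zf$ and
\[
f^0=\cI f_0-\cT\Pi f+\cJ\big(r_0+(1-P)\ell_p\big),\qquad H=\cT_>k+\cJ_>(z\varphi).
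\]
The mass balance gives $|\mathcal M|+|\mathcal M'|\lesssim\e e^{-\sigma t}$. By (R2) and the bounds on $q''$ and $\bar q''$, the function $r_0+(1-P)\ell_p$ is $\e e^{-\sigma t}$ times a profile. Lemmas \ref{lem:BV} and \ref{lem:long} therefore give
\[
[f^0]+[Zf^0]+[KH]+[ZH]\le C_\eta(\Lambda(f_0)+\e).
\]
Keeping $f^0$ and $H$ fixed and starting from zero, define
\begin{align*}
f_{i+1}&=f^0+\cT\Gamma(f_i,f_i)+\cT k_i+\cJ(z_i\varphi),\\
(k_{i+1},z_{i+1})&=(K,Z)\big(f^0+\cT\Gamma(f_i,f_i)+\cT_<k_i+\cJ_<(z_i\varphi)+H\big).
\end{align*}
The triple $(f,k,z)$ is a fixed point of this iteration. Consider the vectors
\[
\mathbf e_i=(\|f_i-f\|_\infty,\|k_i-k\|_\infty,|z_i-z|_\infty)^\top,\qquad\mathbf b_i=([f_i],[k_i],[z_i])^\top .
\]
As long as $\|f\|_\infty+\|f_i\|_\infty\le\eta$, the estimates \eqref{Gam}, \eqref{sup} and \eqref{b2}--\eqref{b5} give, componentwise,
\[
\mathbf e_{i+1}\le C\begin{pmatrix}\eta&1&1\\\eta&\eta&1\\\eta&\eta&\eta\end{pmatrix}\mathbf e_i,\qquad
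\mathbf b_{i+1}\le C\begin{pmatrix}\eta&1&1\\\eta&\eta&\eta\\\eta&1&\eta\end{pmatrix}\mathbf b_i+C_\eta\big(\Lambda(f_0)+\e+|\mathbf e_i|\big).
\]
Both matrices are nilpotent at $\eta=0$, so their cubes are $O(\eta)$. Fix $\eta$ so that the cubes, including the factor $C^3$, have norm at most $\frac12$. Then take $\e_0\ll\eta$. By induction the smallness condition persists, $|\mathbf e_i|\lesssim2^{-i/3}\e$, and $|\mathbf b_i|\lesssim\Lambda(f_0)+\e$. Lower semicontinuity gives \eqref{BV}.
\end{proof}

\section{Comparison of two solutions}\label{s5}

\begin{proposition}\label{prop:stab}
For $i=1,2$, let $(f_i,q_i)$ solve the frozen problem over $\bar q_i$, with
\[
\|wf_i\|_{L^\infty}+\|\bar q_i\|_{W^{2,\infty}}+\e_\Theta\lesssim\e_1\ll1 .
\]
Assume that $\jv w^{-1}\p f_2$ is a finite measure on bounded time intervals. Put
\begin{align*}
\delta(t)&=|\bar q_1-\bar q_2|+|\bar q_1'-\bar q_2'|,\qquad m(t)=\Lambda(f_2(t))+m_0(t),\\
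m_0(t)&=\|wf_2(t)\|_{L^\infty}+|q_2'|+\e_\Theta+\sum_{i=1,2}(\kappa|\bar q_i|+|\bar q_i'|),
\end{align*}
where the $L^\infty$ norm includes the boundary values. Then for $0\le\sigma\le\lambda$ and $T<\infty$,
\begin{equation}\label{stab}
\sup_{t\le T}e^{\sigma t}\Delta(t)\lesssim\Delta(0)+\sup_j\int_{I_j\cap(0,T)}e^{\sigma t}\delta(t)m(t)\,dt ,
\end{equation}
where $\hat f_i$ is the pull-back by $\Phi^{\bar q_i}$. If $\bar q_1=\bar q_2$, the integral is absent and no regularity of $f_2$ is needed.
\end{proposition}

By slicing, $\int_I\Lambda(f_2(t))\,dt$ is the mass of $\jv w^{-1}|\nabla_xf_2|$ over $I$. In particular $m$ is locally integrable.

\begin{proof}
Let $\Psi_t=\Phi^{\bar q_2(t)}\circ(\Phi^{\bar q_1(t)})^{-1}$, $\tilde f(t,x,v)=f_2(t,\Psi_t(x),v)$ and $h=f_1-\tilde f$. We do not transform the velocity, so the collision operators are unchanged. The map $\Psi$ is $C^1$ in $(t,x)$, and $|\p_t\Psi|+|\nabla_x\Psi-\mathrm{Id}|\lesssim\delta$. At corresponding boundary points the temperatures agree, while $n$, $u$ and the maps $p\mapsto W_p$ differ by $O(\delta)$.

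For almost every $v$, the function $f_2(\cdot,v)$ is in $BV$ on bounded time intervals. By the slicing facts of Section \ref{s3}, the limits of $\tilde f$ along straight segments are the pulled-back boundary and initial values of $f_2$. Hence $(h,q_1-q_2)$ solves \eqref{lin} over $\bar q_1$, with sources that we now estimate.

\emph{Interior.} By the chain rule,
\[
g=\Gamma(f_1,h)+\Gamma(h,\tilde f)-\big(\p_t\Psi+(\nabla_x\Psi-\mathrm{Id})v\big)\cdot(\nabla_xf_2)\circ\Psi+\Pi_2f_2-\Pi_1\tilde f ,
\]
where the composition denotes the pulled-back measure. The last difference comes from the Jacobian of $\Psi$ and is $O(\delta m_0)\sqrt\mu$. By \eqref{Gam},
\[
\|g\|_1\lesssim\e_1\|\nu h\|_1+|\delta m|_1 .
\]

\emph{Boundary.} Let $\mathcal B_i(f,p)=\cR_if+r_{0,i}+(1-P_i)\ell^i_p$ be the inflow prescribed by the $i$-th problem. On the incoming set of the first problem,
\[
r=(\cR_1-P_1)h+\big(\mathcal B_1(\tilde f,q_2')-\tilde f\big).
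\]
If $v$ is also incoming for the second problem, then $\tilde f=\mathcal B_2(f_2,q_2')\circ\Psi$. The bracket is then $O(\delta m_0)e^{-|v|^2/5}$, by (R2) and the Lipschitz dependence of the kernels on $u$ and $n$. Otherwise $|c_1\cdot n_1|\lesssim\delta\jv$ and the bracket is $O(m_0)w^{-1}$. With (R1), this gives
\[
|r|_1\lesssim\e_1|h|_1+|\delta m_0|_1 .
\]

\emph{Bodies.} The source is the difference of the two terms $a$ in \eqref{frozen}, plus $\cF_1[\tilde f]-\cF_2[f_2]=O(\delta m_0)$. By (R3), its norm is also bounded by $C(\e_1|h|_1+|\delta m_0|_1)$.

Apply Proposition \ref{prop:L1} on $(0,T)$ and absorb the terms with the factor $\e_1$, which are finite. The bound holds for every $t$, since $\hat f_i/w$ is continuous in time with values in $L^1$. If $\bar q_1=\bar q_2$, then $\Psi$ is the identity and no derivative of $f_2$ occurs.
\end{proof}

A small solution of \eqref{sys} satisfies $|q''|\lesssim\e_1$ by its equation of motion. So the proposition applies to small solutions, with $\bar q_i=q_i$. We always take $\e_0\ll\e_1$.

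\section{Construction of solutions and proof of Theorem \ref{thm1}}\label{s6}

Steps 1--3 apply in both settings. They also prove Theorem \ref{thm2}(b).

\textbf{Step 1. Existence.} The set $\mathcal K$ is convex and compact in $C^1_{\rm loc}([0,\infty))$. Proposition \ref{prop:frozen} defines a map $\mathcal A:\bar q\mapsto q$ of $\mathcal K$ into itself. If $\Lambda(f_0)<\infty$, then \eqref{BV} and \eqref{stab} show that $\mathcal A$ is continuous.

For general $f_0$, truncate and mollify $wf_0$. This gives data with finite $\Lambda$ which satisfy \eqref{data} and converge to $f_0$ in $L^1(w^{-1})$. By the case $\bar q_1=\bar q_2$ of \eqref{stab}, the corresponding maps converge to $\mathcal A$ uniformly on $\mathcal K$. So $\mathcal A$ is continuous in this case too.

The Schauder--Tychonoff theorem gives a fixed point. By Section \ref{s42} it is a small solution of \eqref{sys}, with
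\begin{equation}\label{sol}
\|f\|_\infty+|q|_{\sigma_0}\le C_0\e,\qquad[f]\lesssim\Lambda(f_0)+\e\qquad(\sigma=\sigma_0).
\end{equation}
For $\sigma_0=\lambda$, these are the estimates in Theorem \ref{thm1}(a) and (b), with $q_\infty=q_0+\int_0^\infty q'$.

\textbf{Step 2. Positivity.} Let $F_-=\max(-F,0)$ and $h=F_-/\sqrt\mu\le|f|$. We have $|F|\le\mu+\sqrt\mu|f|$ and
\[
(Q_+(F,F))_-\le Q_+(F_-,|F|)+Q_+(|F|,F_-).
\]
Hence
\[
(\bv\cdot\p+\nu)h\le K_+h+S,\qquad\|S/\nu\|_\infty\lesssim\e\|h\|_\infty,\qquad h\le\cR h\ \text{ on }\gamma_- .
\]
If $h(0)=0$, then \eqref{sup} gives on $[0,\eta]$
\[
\|h\|_\infty\lesssim(\eta+\e)\|h\|_\infty+|Zh|_\infty,\qquad|Zh|_\infty\lesssim(\eta+\e)\|h\|_\infty+\eta|Zh|_\infty .
\]
For small $\eta$ and $\e$ this forces $h=0$ on $[0,\eta]$. Repeating the argument gives $F\ge0$ for all time.

\textbf{Step 3. Uniqueness.} Let $\Lambda(f_0)<\infty$, let $(f_2,q_2)$ be the solution of Step 1, and let $(f_1,q_1)$ be a small solution with the same data. Put $Y(t)=\sup_{s\le t}\Delta(s)$. Then $\delta(t)\le(1+t)Y(t)$, and \eqref{stab} with $\sigma=0$ gives
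\[
Y(T)\lesssim\int_0^T(1+t)\,m(t)Y(t)\,dt .
\]
Since $m$ is locally integrable, $Y=0$.

\textbf{Step 4. Dependence on the data.} In the setting of Theorem \ref{thm1}(c), the decay in (a) and \eqref{sol} give $\int_{I_j}m\lesssim(\Lambda+\e_0)e^{-\lambda j}$. Put
\[
Y(t)=|q_1-q_2|(0)+\sup_{s\le t}e^{\lambda s/2}\Delta(s).
\]
Integrating $q_1'-q_2'$ shows that $\delta\lesssim Y$. So \eqref{stab} with $\sigma=\lambda/2$ yields
\[
Y(T)\lesssim Y(0)+\int_0^Te^{\lambda t/2}m(t)Y(t)\,dt,\qquad\int_0^\infty e^{\lambda t/2}m\,dt\lesssim\Lambda+\e_0 .
\]
Gronwall's inequality gives $Y\le Ce^{C\Lambda}Y(0)$. This completes the proof of Theorem \ref{thm1}. \qed

\section{Stationary problem and proof of Theorem \ref{thm2}}\label{s7}

Now $\kappa>0$ and $\sigma_0=0$, so $\delta\lesssim\Delta$ for any two solutions. Suppose that $(f_2,q_2)$ is a small solution with $[f_2]\le\e_1$, the norm being taken with $\sigma=0$. For any other small solution we then have $\int_{I_j}m\lesssim\e_1$. If $\e_1$ is small, the last term in \eqref{stab} with $\sigma=\lambda$ can be absorbed, and
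\begin{equation}\label{contr}
\Delta(t)\le Ce^{-\lambda t}\Delta(0).
\end{equation}

Let $(f,q)$ be the solution with zero data. By \eqref{sol}, $\|f\|_\infty+|q|_0+[f]\lesssim\e_\Theta$, and $F\ge0$. Every forward time shift of $(f,q)$ is a small solution. By \eqref{contr}, the distance between the states at times $t$ and $t+s$ is $O(e^{-\lambda t})$, uniformly in $s\ge0$. Hence $(\hat f,q,q')(t)$ converges in $L^1(w^{-1})\times\R^{12N}$ to a limit, which must have the form $(\hat f_s,q_s,0)$.

The limit satisfies \eqref{mass} and $\mu+\sqrt\mu f_s\ge0$. Each window $I_j$ contains a time at which $\Lambda(f(t))\lesssim\e_\Theta$. By lower semicontinuity,
\[
\|wf_s\|_{L^\infty}+|q_s|+\Lambda(f_s)\lesssim\e_\Theta .
\]
After decreasing $\e_0$, Section \ref{s6} provides a small solution $(f^\sharp,q^\sharp)$ with data $(f_s,q_s,0)$ and $[f^\sharp]\le\e_1$. Apply \eqref{contr} to this solution and to $(f,q)(\cdot+s)$, and let $s\to\infty$. The initial distance tends to zero, so $(f^\sharp,q^\sharp)(t)=(f_s,q_s)$ for all $t$. Thus $(f_s,q_s)$ is a stationary solution.

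Finally, \eqref{contr} with $(f_2,q_2)=(f_s,q_s)$ is assertion (c). For a second small stationary solution $\Delta$ is constant in time, so (c) forces $\Delta=0$. This proves (a) and completes the proof of Theorem \ref{thm2}. \qed

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{ACMP} K. Aoki, G. Cavallaro, C. Marchioro and M. Pulvirenti, \emph{On the motion of a body in thermal equilibrium immersed in a perfect gas}, ESAIM Math. Model. Numer. Anal. 42 (2008), 263--275.

\bibitem{CMP} S. Caprino, C. Marchioro and M. Pulvirenti, \emph{Approach to equilibrium in a microscopic model of friction}, Comm. Math. Phys. 264 (2006), 167--189.

\bibitem{CDL} S. Chang, R. Duan and S. Liu, \emph{On a free boundary problem of the Boltzmann equation}, arXiv:2607.24053.

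\bibitem{CJ} H. Chen and J. Jin, \emph{Stationary Vlasov--Poisson--Boltzmann system in a convex domain}, arXiv:2606.04960.

\bibitem{CK} H. Chen and C. Kim, \emph{Regularity of stationary Boltzmann equation in convex domains}, Arch. Ration. Mech. Anal. 244 (2022).

\bibitem{CK2} H. Chen and C. Kim, \emph{Gradient decay in the Boltzmann theory of non-isothermal boundary}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{CS} X. Chen and W. Strauss, \emph{Approach to equilibrium of a body colliding specularly and diffusely with a sea of particles}, Arch. Ration. Mech. Anal. 211 (2014).

\bibitem{DZ} R. Duan and Z. Zhang, \emph{Solutions to a moving boundary problem on the Boltzmann equation}, arXiv:1812.04797.

\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim and R. Marra, \emph{Non-isothermal boundary in the Boltzmann theory and Fourier law}, Comm. Math. Phys. 323 (2013).

\bibitem{Gl} R. Glassey, \emph{The Cauchy Problem in Kinetic Theory}, SIAM, 1996.

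\bibitem{G} Y. Guo, \emph{Decay and continuity of the Boltzmann equation in bounded domains}, Arch. Ration. Mech. Anal. 197 (2010).

\bibitem{GKTT} Y. Guo, C. Kim, D. Tonon and A. Trescases, \emph{BV-regularity of the Boltzmann equation in non-convex domains}, Arch. Ration. Mech. Anal. 220 (2016).

\bibitem{IS} A. Iatcenko and W. Sun, \emph{Uniqueness of solutions to a gas-disk interaction system}, arXiv:1903.09886.

\bibitem{K} C. Kim, \emph{Formation and propagation of discontinuity for Boltzmann equation in non-convex domains}, Comm. Math. Phys. 308 (2011).

\bibitem{Ko} K. Koike, \emph{Motion of a rigid body in a special Lorentz gas: loss of memory effect}, arXiv:1802.04414.

\bibitem{M} S. Mischler, \emph{Kinetic equations with Maxwell boundary conditions}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

\bibitem{N} J. Ne\v cas, \emph{Sur les normes \'equivalentes dans $W^{(k)}_p(\Omega)$ et sur la coercivit\'e des formes formellement positives}, in \'Equations aux d\'eriv\'ees partielles, Presses de l'Universit\'e de Montr\'eal, 1966.

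\end{thebibliography}
\end{document}
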